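\documentclass[12pt]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\ctens}{\mathbin{\widehat{\otimes}}}
\newcommand{\G}[1]{{\Gamma}_{#1}}

\newcommand{\prf}{\medskip \noindent {\it Proof.} \quad}
\newcommand{\fin}{\quad $\square$ \medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Gaussian and Eisenstein Bianchi Groups]{The Cohomology of the Gaussian and Eisenstein Bianchi Groups in All Weights}
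\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Bianchi cuspidal eigenform of level one over $\Q(i)$ or $\Q(\sqrt{-3})$, of any weight, is a base change from $\Q$. This gives closed formulas for the dimensions of the cohomology of the two corresponding Bianchi groups in all weights. The proof combines a congruence for Hecke eigenvalues with an estimate in Sen's theory of $p$-adic Galois representations.
\end{abstract}

\maketitle

\section{Introduction}
Let $\calO_d$ be the ring of integers of $\Q(\sqrt{-d})$ and let $\G{d} = PSL_2(\calO_d)$. Berkove \cite{Be} calculated the ring $H^*(\G{d};\Z)$ for eight values of $d$, and ended by asking how much number theory the cohomology of a Bianchi group detects. The trivial module is the first of a sequence of coefficient modules
$$E_k = \mathrm{Sym}^k(\C^2) \otimes \overline{\mathrm{Sym}^k(\C^2)}, \qquad k \geq 0,$$
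and the cuspidal part of $H^1(\G{d};E_k)$ is a space of Bianchi cusp forms of weight $k+2$. Any one of these spaces can be calculated from a presentation of the group. The basic problem is to describe them all. For the modular group the dimensions are given by an Euler characteristic. For a Bianchi group the cuspidal classes in degrees 1 and 2 cancel in the Euler characteristic, and as far as we know there has been no $d$ for which a dimension formula, or even an asymptotic formula, was available.

Some classes come from classical modular forms by base change, or from Hecke characters. Finis, Grunewald and Tirao \cite{FGT} counted these, which gives a lower bound linear in $k$. Their machine calculations found other classes only for $(d,k) = (7,12)$ and $(11,10)$, raising the question whether, for a fixed field, other classes occur in only finitely many weights. Further calculations are in \cite{R-S}. In the opposite direction, the trivial upper bound of order $k^2$ was lowered to $k^2/\log k$ in \cite{FGT}, to $k^{5/3+\epsilon}$ by Marshall \cite{Ma}, to $k^{3/2+\epsilon}$ by Hu \cite{Hu}, and to a constant multiple of $k$ by Fu \cite{Fu}.

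Here we solve the problem for $d=1$ and $d=3$. We show that for these two fields every cuspidal eigenclass, in every weight, is a base change (Theorem \ref{BC}). The same holds for the principal congruence subgroup at the ramified prime. The dimension of $H^j(\G{d};E_k)$ for all $j$ and $k$ follows (Theorem \ref{DIM}). For instance, the cuspidal part of $H^1(PSL_2(\Z[i]);E_k)$ has dimension $\lfloor (k-1)/3 \rfloor$ when $k$ is odd, and when $k$ is even it has the dimension of the space of cusp forms of weight $k+2$ for $SL_2(\Z)$.

The proof takes place at the ramified prime $p$, which is 2 or 3. The $p$-adic Galois representation of an eigenclass factors through a free pro-$p$ group on two generators, so it is a point of a three-dimensional space of representations. It lies on the surface where the Sen weights at the two embeddings of the field agree. This surface contains the locus of base changes, and we show that in an explicit neighborhood of the trivial representation it contains nothing else. A calculation with modular symbols shows that all eigenclasses, whatever their weight, fall in this neighborhood.

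Several of the ideas have been used before. Calegari and Mazur \cite{C-M} used the equality of the two sets of weights to limit the number of Bianchi forms in nearly ordinary families, and Calegari and Dunfield \cite{C-D} used Galois representations with little ramification to study the vanishing of cohomology. The description of deformations by matrices for the generators of a pro-$p$ group goes back to Boston and Mazur; see \cite{Bo}. Our congruence is an analogue of Hatada's congruences for $SL_2(\Z)$ \cite{Hat}. The descent in Lemma \ref{SEN} is the method of Tate and Sen \cite{Ta,Sen}, in the form given in \cite{B-C}. We apply it to a non-cyclotomic tower, chosen to make the constants as small as possible.

Section 2 fixes notation and states the results we quote. Section 3 contains the congruence and the local calculations. Section 4 treats representations near the trivial one, and Section 5 deduces the theorems on $\G1$ and $\G3$.

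\section{Background}
From now on $d$ is 1 or 3, $K = \Q(\sqrt{-d})$ and $\calO = \calO_d$. Let $\omega$ be a primitive cube root of unity. We use the following notation, in which $\fp$ is the prime above $p$ and $-q$ is the discriminant of $K$.

\medskip
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}
  \hline
  $d$ & $p$ & $\fp$ & $q$ & $\nu$ & $\sigma$ \\
  \hline
  1 & 2 & $(1+i)$ & 4 & $2+2i$ & 3 \\
  \hline
  3 & 3 & $(\sqrt{-3})$ & 3 & $3\omega$ & 2 \\
  \hline
\end{tabular}
\end{center}
\medskip

Put $\fn = (\nu)$ and $r_0 = 1/(p-1)$. In both cases
\begin{equation}
\fn = \bar{\fn} = \Z\nu \oplus \Z\bar\nu, \qquad \fn^2 = (p^{\sigma}), \qquad q \in \fn, \qquad 2\sigma > 5r_0.
\label{NUM}
\end{equation}
The map $\calO^\times \to (\calO/\fn)^\times$ is a bijection. Hence every prime ideal other than $\fp$ has a unique generator $\pi \equiv 1$ mod $\fn$, and the letter $\pi$ always denotes such a generator. The units congruent to 1 mod $\fp$ form a group $W$ of order $q$.

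We fix an isomorphism $\C \cong \overline{\Q}_p$, and let $v$ be the valuation on $\C_p$ with $v(p)=1$. The closure of $K$ in $\overline{\Q}_p$ is a ramified quadratic extension $F$ of $\Q_p$, with absolute Galois group $G_F$. The letter $L$ denotes a finite extension of $F$, which we enlarge when necessary.

For an ideal $I$, let $\Gamma(I)$ be the kernel of $SL_2(\calO) \to SL_2(\calO/I)$. The topological input is the following fact.

\begin{lemma} \label{LINK}
The group $\Gamma(\fn)$ is generated by elements that fix a point of $\PP^1(K)$.
\end{lemma}

\prf Since $-1 \notin \Gamma(\fn)$, this group embeds in $\G{d}$. In both cases ${\mathbb H}^3/\Gamma(\fn)$ is the complement of a link in $S^3$ \cite[Theorem 1.1]{BGR}. A link group is generated by meridians, and these are parabolic. \fin

We realize $E_k$ as the space of polynomials that are homogeneous of degree $k$ in $X,Y$ and homogeneous of degree $k$ in $\bar X, \bar Y$. A matrix $g \in M_2(\calO)$ acts on the right, by the substitution $g$ in the first pair of variables and $\bar g$ in the second. For $\Gamma$ of finite index in $SL_2(\calO)$, let $H^j_{\cusp}(\Gamma;E_k)$ be the kernel of restriction to the stabilizers of the points of $\PP^1(K)$.

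Let $\Div^0$ be the group of divisors of degree zero on $\PP^1(K)$, and write $\{x,y\}$ for the divisor $(y)-(x)$. Matrices act on homomorphisms $\varphi : \Div^0 \to E_k$ by $(\varphi|g)(D) = \varphi(gD)|g$. A {\it modular symbol} for $\Gamma$ is a $\Gamma$-invariant homomorphism. By the Euclidean algorithm, $\Div^0$ is generated by the $SL_2(\calO)$-translates of $\{0,\infty\}$, so the modular symbols form a finite-dimensional space. The long exact sequence of $0 \to \Div^0 \to \Z[\PP^1(K)] \to \Z \to 0$ shows that this space maps onto $H^1_{\cusp}(\Gamma;E_k)$. For $\Gamma = \Gamma(I)$ with $I$ dividing $\fn$, the map commutes with the Hecke operators
\begin{equation}
T_\pi \varphi = \varphi|g_\infty + \sum_{u} \varphi|g_u, \qquad
g_\infty = \begin{pmatrix} \pi & 0 \\ 0 & 1 \end{pmatrix}, \quad
g_u = \begin{pmatrix} 1 & u \\ 0 & \pi \end{pmatrix}.
\label{HECKE}
\end{equation}
Here $u$ runs through representatives in $\fn$ for $\calO/\pi$. These matrices represent the $\Gamma(I)$-cosets in the set of integral matrices of determinant $\pi$ that are congruent to 1 mod $I$. In particular $T_\pi$ commutes with the action of $GL_2(\calO)$.

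Let $U \subset GL_2(\calO_F)$ be the principal congruence subgroup of level $\fn$. Since the ray class group of $K$ modulo $\fn$ is trivial, the Eichler-Shimura-Harder isomorphism \cite{Har} takes the form
\begin{equation}
H^1_{\cusp}(\Gamma(\fn);E_k) \cong \bigoplus_{\Pi} \Pi_{\fp}^{U}.
\label{ESH}
\end{equation}
The sum is over the cuspidal automorphic representations $\Pi$ of $GL_2$ over $K$ that have weight $k+2$, have trivial central character, and are unramified outside $\fp$. The isomorphism respects the action of $SL_2(\calO/\fn)$, and $T_\pi$ acts on the summand of $\Pi$ by a scalar $a_\pi$. If $a_\pi = a_{\bar\pi}$ for all $\pi$, then by strong multiplicity one and \cite{La}, $\Pi$ is the base change of a classical newform of weight $k+2$.

Next we recall Sen weights \cite{Sen}. Let $V$ be a continuous representation of $G_F$ over $L$. Its {\it Sen weights}, for the given embedding $F \subset L$, are the eigenvalues of Sen's operator on the $L \otimes_F \C_p$-module $V \otimes_F \C_p$. They depend only on this semilinear representation, and they do not change when $V$ is replaced by its semisimplification. We normalize them so that the cyclotomic character has weight 1, and normalize the reciprocity map so that this character is the norm on $\calO_F^\times$. A character that is given by $u \mapsto \exp(m \log u + m' \log \bar u)$ on the units close to 1 then has weight $m$ \cite[Appendix to Chapter III]{Se1}.

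Let $c$ be a complex conjugation in $\Gal(\overline{\Q}/\Q)$. For a representation $\rho$ of $\Gal(\overline{\Q}/K)$, put $\rho^c(g) = \rho(cgc^{-1})$. The Sen weights of $\rho$ are those of its restriction to $G_F$. Those of $\rho^c$ are the weights of $\rho$ at the other embedding of $F$.

\begin{lemma} \cite{HST,Tay,B-H,Mo}. \label{GALOIS}
For each $\Pi$ in Formula \ref{ESH} there is a continuous representation $\rho : \Gal(\overline{\Q}/K) \to GL_2(L)$, unramified outside $\fp$, under which the Frobenius element at $\pi$ has trace $a_\pi$ and determinant $(\pi\bar\pi)^{k+1}$. Both $\rho$ and $\rho^c$ have Sen weights $0$ and $k+1$.
\end{lemma}

For the last assertion see \cite{Mo}. When $\Pi$ is not a base change, the representation of $\Gal(\overline{\Q}/\Q)$ induced from $\rho$ is attached to a Siegel eigenform of weight $(k+2,2)$, and has Sen weights $0,0,k+1,k+1$. The determinant of $\rho$ then forces the weights $0$ and $k+1$ at each embedding. We do not need to know that $\rho$ is de Rham.

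\section{Initial Calculations}
We begin with the congruence. It holds modulo 8 when $d=1$ and modulo 9 when $d=3$.

\begin{lemma} \label{CONG}
Let $(a_\pi)$ be a system of Hecke eigenvalues in $H^1_{\cusp}(\Gamma(\fp);E_k)$. Then
$v\left(a_\pi - 1 - (\pi\bar\pi)^{k+1}\right) \geq \sigma$ for all $\pi$.
\end{lemma}

\prf Let $\Gamma^+$ be the group of matrices in $GL_2(\calO)$ congruent to 1 mod $\fp$. The determinant identifies $\Gamma^+/\Gamma(\fp)$ with $W$. So there are a character $\kappa$ of $W$ and a non-zero modular symbol $\varphi$ with $T_\pi \varphi = a_\pi \varphi$ for all $\pi$ and $\varphi|g = \kappa(\det g)\varphi$ for all $g \in \Gamma^+$. The translates of $\varphi$ by $SL_2(\calO)$ have the same properties.

Let $\Lambda \subset E_k$ consist of the polynomials with coefficients in $\overline{\Z}_p$, and put $e = \{0,\infty\}$. After scaling and translating $\varphi$, we may assume that all of its values lie in $\Lambda$ and that some coefficient of $\varphi(e)$ is a unit.

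We first work modulo $\fn$. A matrix congruent to 1 mod $\fn$ acts trivially on $\Lambda/\fn\Lambda$. Therefore $\gamma \mapsto \varphi(\{x,\gamma x\})$ is a homomorphism $\Gamma(\fn) \to \Lambda/\fn\Lambda$ which does not depend on $x \in \PP^1(K)$. It vanishes by Lemma \ref{LINK}. Thus $\varphi(\{x,y\})$ mod $\fn$ depends only on the $\Gamma(\fn)$-orbits of $x$ and $y$.

Let $g$ be one of the matrices in Formula \ref{HECKE}, and let $w \in \calO^2$ be primitive. One of $gw$ and $gw/\pi$ is a primitive vector, and it is congruent to $w$ mod $\fn$. Congruent primitive vectors lie in the same $\Gamma(\fn)$-orbit. So $g$ preserves each $\Gamma(\fn)$-orbit in $\PP^1(K)$, and in particular
$$ \delta_u := (\varphi|g_u)(e) - \varphi(e) \in \fn\Lambda. $$

To gain a second factor of $\fn$ we use the matrices $h_\zeta = \diag(\zeta,1)$, $\zeta \in W$, which fix $e$. The group $W$ acts freely on the non-zero elements of $\calO/\pi$, so we may choose the set of representatives $u$ to contain 0 and be stable under $W$. From $g_{u/\zeta} = h_\zeta^{-1} g_u h_\zeta$ we get
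$$\delta_{u/\zeta} = \kappa(\zeta)^{-1}\, \delta_u|h_\zeta.$$
Every monomial is an eigenvector for the $h_\zeta$, so the operator $\sum_\zeta \kappa(\zeta)^{-1} h_\zeta$ multiplies it by $0$ or by $q$. Hence the sum of the $\delta_u$ over a non-zero $W$-orbit lies in $q\fn\Lambda \subset \fn^2\Lambda$. With $N = \pi\bar\pi$, this gives
$$ \sum_{u \neq 0} (\varphi|g_u)(e) \equiv (N-1)\varphi(e) \mod \fn^2\Lambda.$$

The two remaining matrices $g_0$ and $g_\infty$ fix $e$. They multiply a given monomial by numbers $A$ and $B$ with $A \equiv B \equiv 1$ mod $\fn$ and $AB = N^k$. Since $(A-1)(B-1) \in \fn^2$, we have $A+B \equiv 1+N^k$ mod $\fn^2$. Adding all the terms,
$$ a_\pi \varphi(e) \equiv (N + N^k)\varphi(e) \equiv (1+N^{k+1})\varphi(e) \mod \fn^2\Lambda.$$
As $\varphi(e)$ has a unit coefficient and $\fn^2 = (p^\sigma)$, the lemma follows. \fin

Let $G$ be the Galois group of the maximal pro-$p$ extension of $K$ unramified outside $\fp$. The class number of $K$ is one, so the reciprocity map at $\fp$ identifies $G^{ab}$ with $\calO_F^\times/\calO^\times \cong 1+\fn\calO_F$. Since $v(\nu) > r_0$, the logarithm identifies this group with $\Z_p\nu \oplus \Z_p\bar\nu$. These identifications commute with $c$. Let $\alpha_1, \alpha_2 : G \to \Z_p$ be the two coordinates, so that on units
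$$\log u = \alpha_1(u)\nu + \alpha_2(u)\bar\nu.$$
Choose $a \in G$ mapping to $\nu$ and put $b = cac^{-1}$. Conjugation by $c$ interchanges $a$ and $b$.

\begin{lemma} \label{FREE}
The group $G$ is the free pro-$p$ group on $a$ and $b$. A continuous character of $G$ with values $\lambda$ at $a$ and $\mu$ at $b$ has Sen weight $\beta(\log\lambda + \theta\log\mu)$, where $\beta = \nu/(\nu^2-\bar\nu^2)$ and $\theta = -\bar\nu/\nu$. Moreover $v(1-\theta^2) = r_0$.
\end{lemma}

\prf Freeness is well known; see \cite[Chapters VIII and X]{NSW}. The field $K$ is totally complex and contains the $p$-th roots of unity, so $H^2(G;{\mathbb F}_p)$ injects into $H^2(\calO[1/p];\mu_p)$. This group vanishes because $\calO[1/p]$ has trivial Picard group and, there being only one prime above $p$, trivial Brauer group. Hence $G$ is free, and $a,b$ form a basis because their images form a basis of $G^{ab}$.

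On units we have
$$\alpha_1(u) = \frac{\nu\log u - \bar\nu \log\bar u}{\nu^2-\bar\nu^2}, \qquad
\alpha_2(u) = \frac{\nu\log \bar u - \bar\nu \log u}{\nu^2-\bar\nu^2}.$$
The Sen weight is the coefficient of $\log u$ in $\alpha_1(u)\log\lambda + \alpha_2(u)\log\mu$. Finally, $1-\theta^2$ equals 2 when $d=1$ and $1-\omega^2$ when $d=3$. \fin

Let $F_\infty = \bigcup F_n$ be the $\Z_p$-extension of $F$ cut out by $\alpha_1$, with $[F_n:F] = p^n$. It is totally ramified, since $\alpha_1$ maps the units onto $\Z_p$. Let $\widehat{F}_\infty$ be its completion, and let $\gamma$ be the generator of $\Gal(F_\infty/F)$ with $\alpha_1(\gamma) = 1$. The next lemma is the reason for using this tower.

\begin{lemma} \label{TOWER}
There is a $\gamma$-stable closed $F$-subspace $V$ such that $\widehat{F}_\infty = F \oplus V$, and neither projection lowers valuations. The operator $\gamma-1$ is bijective on $V$, and its inverse lowers valuations by at most $r_0$.
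\end{lemma}

\prf Put $m_0 = 2p/(p-1)$, so that $\fn = \fp^{m_0-1}$. Then $\nu - \bar\nu \in \fp^{m_0}$ and $\fp^{m_0+1} = p\fn$. It follows that $\alpha_1$ maps $1+\fp^{m_0+2n}\calO_F$ onto $p^n\Z_p$, and maps $1+\fp^{m_0+2n+1}\calO_F$ onto $p^{n+1}\Z_p$. By local class field theory \cite[Chapter XV]{Se2}, the upper ramification jumps of $F_\infty/F$ are $m_0+2n$, $n \geq 0$. Passing to the lower numbering, the jump of $F_{n+1}/F_n$ is
$$ m_0 + 2(p + p^2 + \cdots + p^n) = \frac{p}{p-1}\cdot 2p^n. $$
Since $F_n$ has absolute ramification index $2p^n$, this is the largest jump that a cyclic extension of degree $p$ can have. Now $F_n$ contains a primitive $p$-th root of unity $\zeta_p$, and adjoining the $p$-th root of a unit gives a smaller jump \cite[Chapter III, \S 2]{F-V}. Therefore $F_{n+1} = F_n(\varpi)$, where $\varpi^p$ is a uniformizer of $F_n$.

Let $V_n = F_n\varpi \oplus \cdots \oplus F_n\varpi^{p-1}$. This is the kernel of the trace to $F_n$, so it is stable under $\gamma$. Non-zero elements of different summands $F_n\varpi^j$, $0 \leq j < p$, have different valuations. So in the decomposition $F_\infty = F \oplus V_0 \oplus V_1 \oplus \cdots$, the valuation of an element is the minimum of the valuations of its components. Let $V$ be the closure of the sum of the $V_n$.

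The element $\gamma^{p^n}$ acts on each summand $F_n\varpi^j$ of $V_n$ by a primitive $p$-th root of unity, and $v(\zeta_p-1) = r_0$. Since $\gamma-1$ divides $\gamma^{p^n}-1$, for $x \in V_n$ we get
$$ v((\gamma-1)x) \leq v((\gamma^{p^n}-1)x) = v(x) + r_0.$$
Each $V_n$ is finite-dimensional, so $\gamma-1$ is bijective on it. The bound is uniform in $n$, so the same holds on $V$. \fin

In the next lemma, a Tate algebra over $L$ carries its Gauss valuation, also written $v$. The valuation of a matrix is the minimum of the valuations of its entries.

\begin{lemma} \label{SEN}
Let $R$ be a Tate algebra over $L$, and let $r > r' > r_0$. Let $\rho : G_F \to GL_2(R)$ be a continuous representation with $v(\rho(g)-1) \geq r$ for all $g$. Then there is an element $\Phi \in R$ with $v(\Phi) \geq 2r'$ such that, for every point $P : R \to \overline{\Q}_p$, the product of the Sen weights of the specialization $\rho_P$ is $\beta^2\Phi(P)$.
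\end{lemma}

\prf We regard $A_g = \rho(g)$ as a cocycle with values in $GL_2(R \ctens_F \C_p)$, and simplify it by changes of basis $A_g \mapsto M^{-1}A_g\, g(M)$. The ring $R \ctens_F \C_p$ has the tensor product valuation.

We first make the cocycle trivial on $H = \Gal(\overline{F}/F_\infty)$. Put $\epsilon = r-r'$, and suppose that $v(A_h - 1) \geq m \geq r$ on $H$. Given any $m'$, choose an open normal subgroup $H'$ of $H$ on which $v(A_h-1) \geq m'$. Since $F_\infty/F$ is a totally ramified $\Z_p$-extension, a theorem of Tate \cite[\S 3.2]{Ta} provides an element $y \in \overline{F}$, fixed by $H'$, with $v(y) \geq -\epsilon$ and $\sum_{h \in H/H'} h(y) = 1$. Put $M = \sum h(y)A_h$, where $h$ runs through coset representatives. Then $v(M-1) \geq m-\epsilon$, and the cocycle relation gives
$$v(M^{-1}A_h\,h(M) - 1) \geq m'-\epsilon \qquad \text{for all } h \in H.$$
We repeat this step with $m'$ increasing to infinity. The product of the matrices $M$ converges to a matrix $M_\infty$ with $v(M_\infty - 1) \geq r'$. In the new basis the cocycle is trivial on $H$, so it comes from a cocycle on $\Gal(F_\infty/F)$ with values in $GL_2(R \ctens_F \widehat{F}_\infty)$. Its value $A$ at $\gamma$ satisfies $v(A-1) \geq r'$.

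Next we descend to $R$. The bounds of Lemma \ref{TOWER} persist after tensoring with $R$. Write $A = 1+A_0+A_1$, where $A_0$ has entries in $R$ and $A_1$ has entries in $R \ctens_F V$. Both have valuation at least $r'$. Put $B = (1-\gamma)^{-1}A_1$, so that $v(B) \geq v(A_1)-r_0 > 0$. Then
$$ (1+B)^{-1}A\,\gamma(1+B) = 1 + (1+B)^{-1}\bigl(A_0 + (A-1)\gamma(B)\bigr). $$
The right side differs from $1+A_0$ by a matrix of valuation at least $r'+v(B) \geq v(A_1)+r'-r_0$. So this change of basis preserves the inequality $v(A-1) \geq r'$ and raises $v(A_1)$ by at least $r'-r_0$. Repeating it and passing to the limit, we may assume that $A \in GL_2(R)$.

The cocycle is now $g \mapsto A^{\alpha_1(g)}$. So $\rho_P$ has the same Sen weights as the representation $g \mapsto A(P)^{\alpha_1(g)}$. By Lemma \ref{FREE} these are the eigenvalues of $\beta \log A(P)$. Since $r' > r_0$ we have $v(\log A) \geq r'$, and we take $\Phi = \det(\log A)$. \fin

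\section{Representations Near the Trivial Representation}
In this section we show that a representation of $G$ which satisfies the congruence of Lemma \ref{CONG} is invariant under $c$ as soon as its Sen weights are. We use repeatedly that the semisimplification of a two-dimensional representation of $G$ is determined by the determinants of $a$ and $b$ and the traces of $a$, $b$ and $ab$. In particular, suppose that $\det\rho(a) = \det\rho(b)$. Since $\tr\rho(ab) = \tr\rho(ba)$, the representations $\rho$ and $\rho^c$ then have the same semisimplification exactly when $\tr\rho(a) = \tr\rho(b)$.

\begin{theorem} \label{RIGID}
Let $\rho : G \to GL_2(L)$ be a continuous representation with $\det\rho^c = \det\rho$, such that
$$ v(\det\rho(g)-1) \geq \sigma/2 \quad \text{and} \quad v(\tr\rho(g) - 1 - \det\rho(g)) \geq \sigma $$
for all $g \in G$. If $\rho$ and $\rho^c$ have the same Sen weights, then $\tr\rho = \tr\rho^c$.
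\end{theorem}

\prf Since $2\sigma > 5r_0$, we can choose rational numbers $r_0 < r' < r \leq \sigma/2$ so close to $r_0$ that
\begin{equation}
2\sigma + 2r' - 6r > r_0.
\label{ROOM}
\end{equation}
Choose $t \in L$ with $v(t) = r$, and let $D = \det\rho(a) = \det\rho(b)$.

We place $\rho$ in a family. Let $R$ be the Tate algebra over $L$ in the three variables $(\lambda-1)/t$, $(\mu-1)/t$ and $z/t^2$. Put $\lambda' = D/\lambda$ and $\mu' = D/\mu$. The matrices in the assignment
$$ a \mapsto \begin{pmatrix} \lambda & t \\ 0 & \lambda' \end{pmatrix}, \qquad
b \mapsto \begin{pmatrix} \mu & 0 \\ z/t & \mu' \end{pmatrix} $$
are congruent to 1 mod $t$, so modulo any power of $t$ they generate a finite $p$-group. By Lemma \ref{FREE} they define a continuous representation $G \to GL_2(R)$ which is trivial mod $t$. The trace of $ab$ is $\lambda\mu+\lambda'\mu'+z$. Let $\rho_P$ be the specialization at $P = (\lambda,\mu,z)$. Comparing traces shows that $\rho_P^c$ has the same semisimplification as the specialization at $(\mu,\lambda,z)$.

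Apply Lemma \ref{SEN} to the restriction of this family to $G_F$, obtaining $\Phi \in R$. Put
$$ \Delta = \log\lambda\,\log\lambda' - \log\mu\,\log\mu' = -(\log\lambda-\log\mu)(\log\lambda-\log\mu'), $$
where the second equality uses $\lambda\lambda' = \mu\mu'$, and define
$$ \Psi = \Phi(\lambda,\mu,z) - \Phi(\mu,\lambda,z) - (1-\theta^2)\Delta. $$
Then $\Psi \in R$ and $v(\Psi) \geq 2r'$. We claim that $\Psi$ vanishes on the zero set of each of the four functions
$$ f_1 = \frac{\lambda-\mu}{t}, \quad f_2 = \frac{\lambda-\mu'}{t}, \quad f_3 = \frac{z}{t^2}, \quad
f_4 = \frac{z+(\lambda-\lambda')(\mu-\mu')}{t^2}. $$

Where $f_1$ or $f_2$ vanishes, $a$ and $b$ have the same trace. So the two values of $\Phi$ agree, and also $\Delta = 0$.

Where $f_3$ vanishes, the semisimplification of $\rho_P$ is the sum of the two characters whose values at $(a,b)$ are $(\lambda,\mu)$ and $(\lambda',\mu')$. By Lemma \ref{FREE},
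\begin{eqnarray*}
\Phi(\lambda,\mu,z) & = & (\log\lambda+\theta\log\mu)(\log\lambda'+\theta\log\mu'), \\
\Phi(\mu,\lambda,z) & = & (\log\mu+\theta\log\lambda)(\log\mu'+\theta\log\lambda').
\end{eqnarray*}
The difference is $(1-\theta^2)\Delta$. Where $f_4$ vanishes, the trace of $ab$ is $\lambda\mu'+\lambda'\mu$, so the semisimplification is the sum of the characters with values $(\lambda,\mu')$ and $(\lambda',\mu)$. The same calculation applies with $\mu$ and $\mu'$ interchanged, which does not change $\Delta$. This proves the claim.

Each $f_j$ has Gauss valuation zero, and is the sum of one of the three variables and a function of the other two. So $R/(f_j)$ is a Tate algebra in two variables. It follows that $f_j$ is a prime element and that it divides $\Psi$. The four primes have different zero sets, so $\Psi = f_1f_2f_3f_4\Psi_1$ with $\Psi_1 \in R$. The Gauss valuation is additive on products, so $v(\Psi_1) \geq 2r'$.

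Now let $P$ be the point that corresponds to $\rho$. That is, let $\lambda,\lambda'$ be the eigenvalues of $\rho(a)$, let $\mu,\mu'$ be those of $\rho(b)$, and put $z = \tr\rho(ab)-\lambda\mu-\lambda'\mu'$. By hypothesis, the sum of $\lambda-1$ and $\lambda'-1$ has valuation at least $\sigma/2$, and their product has valuation at least $\sigma$. So each has valuation at least $\sigma/2$. The same holds for $\mu-1$ and $\mu'-1$. Also
$$ z = \bigl(\tr\rho(ab)-1-D^2\bigr) + (1-\lambda\mu)(1-\lambda'\mu') $$
has valuation at least $\sigma$. Thus $P$ is indeed a point of $R$, the representations $\rho_P$ and $\rho$ have the same semisimplification, and $f_3(P)$ and $f_4(P)$ have valuation at least $\sigma-2r$.

Put $w = (\lambda-\mu)(\lambda-\mu')$, and suppose that $w \neq 0$. The factorization of $\Psi$ and Formula \ref{ROOM} give
$$ v(\Psi(P)) \geq (v(w)-2r) + 2(\sigma-2r) + 2r' > v(w) + r_0. $$
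On the other hand, $\rho$ and $\rho^c$ have the same Sen weights, so $\Psi(P) = -(1-\theta^2)\Delta(P)$. The logarithm is an isometry on the disc $v(x-1) > r_0$, so $v(\Delta(P)) = v(w)$. By Lemma \ref{FREE} we get $v(\Psi(P)) = v(w)+r_0$, a contradiction.

Hence $w=0$. This means that $\tr\rho(a) = \tr\rho(b)$, and therefore $\tr\rho = \tr\rho^c$. \fin

\section{The Bianchi Groups $\G1$ and $\G3$}

\begin{theorem} \label{BC}
Let $d$ be $1$ or $3$, and let $k \geq 0$. Every cuspidal automorphic representation that contributes to $H^1_{\cusp}(\Gamma(\fp);E_k)$ is the base change of a classical newform of weight $k+2$. In particular, $H^1_{\cusp}(\G{d};E_k)$ is spanned by base change classes.
\end{theorem}

\prf Let $\Pi$ be such a representation, and let $\rho$ be given by Lemma \ref{GALOIS}. Its determinant is the $(k+1)$-st power of the cyclotomic character, which is invariant under $c$. Since $\pi\bar\pi \equiv 1$ mod $\fn$ and $v(\nu) = \sigma/2$, Lemma \ref{CONG} shows that the two inequalities of Theorem \ref{RIGID} hold at all Frobenius elements. By the Chebotarev density theorem they hold everywhere.

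In particular, every element has characteristic polynomial $(X-1)^2$ in the reduction of $\rho$. So the image of $\rho$ is a pro-$p$ group, and $\rho$ factors through $G$. Both $\rho$ and $\rho^c$ have Sen weights $0$ and $k+1$, so Theorem \ref{RIGID} gives $\tr\rho = \tr\rho^c$. Thus $a_\pi = a_{\bar\pi}$ for all $\pi$, and $\Pi$ is a base change. \fin

Let $m_j$ and $s_j$ be the dimensions of the spaces of modular forms and of cusp forms of weight $j$ for $SL_2(\Z)$. Both are zero if $j$ is negative or odd. For even $j \geq 4$, the number $s_j$ is $\lfloor j/12 \rfloor - 1$ if $j \equiv 2$ mod 12, and is $\lfloor j/12 \rfloor$ otherwise.

\begin{theorem} \label{DIM}
Let $d$ be $1$ or $3$, and let $k \geq 1$. The dimension $c_k$ of $H^1_{\cusp}(\G{d};E_k)$ is given by the following table.

\medskip
\begin{center}
\begin{tabular}{|l|c|c|}
  \hline
   & $d=1$ & $d=3$ \\
  \hline
  $k$ odd & $\lfloor (k-1)/3 \rfloor$ & $\lfloor (k-1)/6 \rfloor$ \\
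  \hline
  $k \equiv 2, 4 \bmod 6$ & $s_{k+2}$ & $2s_{k+2}$ \\
  \hline
  $k \equiv 0 \bmod 6$ & $s_{k+2}$ & $2s_{k+2}+1$ \\
  \hline
\end{tabular}
\end{center}
\medskip

\noindent The space $H^1(\G{d};E_k)$ has dimension $c_k+1$ if the order of $\calO^\times$ divides $2k+2$, and dimension $c_k$ otherwise. The space $H^2(\G{d};E_k)$ has dimension $c_k+1$, and the cohomology vanishes in all other degrees.
\end{theorem}

\prf By Theorem \ref{BC} we have to count base changes. This was done for all fields in \cite{FGT}; we include the short count for our two.

Take $SL_2(\calO/\fn)$-invariants in Formula \ref{ESH} and decompose them under $GL_2(\calO/\fn)$. This group acts through characters $\kappa\circ\det$, and $\kappa^2=1$ because the central character is trivial. The cyclic group $(\calO/\fn)^\times$ has two such characters $\kappa$. The $\kappa$-part of $\Pi_\fp$ is a line if $\Pi_\fp$ is the twist of an unramified representation by a character extending $\kappa$, and is zero otherwise.

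Let $n_\kappa$ be the number of newforms $f$ of weight $k+2$, unramified outside $p$, whose local base change at $p$ has this form. Let $\chi$ be the quadratic character of $K$. The newforms with the same base change as $f$ are $f$ and $f \otimes \chi$, and the base change is cuspidal unless $f = f \otimes \chi$. In that case $f$ comes from a Hecke character of $K$ whose infinity type and restrictions to the local units are prescribed. There is at most one such character, as $K$ has class number one. So $\kappa$ contributes $\lfloor n_\kappa/2 \rfloor$ to $c_k$.

Suppose first that $\kappa$ is trivial. The local parameter of $f$ at $p$ has no monodromy, and inertia acts by $1 \oplus 1$, $\chi \oplus \chi$ or $1 \oplus \chi$. For even $k$ we get the forms of level one and their twists by $\chi$, so $n_\kappa = 2s_{k+2}$. For odd $k$ we get the forms of level $q$ and character $\chi$. The classical dimension formula gives $n_\kappa = (k-1)/2$ when $d=1$, and $n_\kappa = \lfloor (k-1)/3 \rfloor$ when $d=3$.

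Now suppose that $\kappa$ is non-trivial. If $\varpi$ generates $\fp$, then $\bar\varpi/\varpi$ is a non-square in $\calO^\times$, so $\kappa(\bar\varpi/\varpi) = -1$. An extension $\tilde\kappa$ of $\kappa$ to $F^\times$ therefore differs from its conjugate by the unramified quadratic character. Hence the possible local parameters of $f$ are the irreducible representations induced from the characters $\tilde\kappa$, and these are the unramified twists of a single one. The conductor of $\kappa$ has norm $q$, so this parameter has conductor $q^2$. It is invariant under twisting by $\chi$ and by the unramified quadratic character. So it is also induced from a character of conductor $q$ of the unramified quadratic extension of $\Q_p$. The ratio of that character to its conjugate is $\chi$ composed with the norm, which again has conductor $q$.

The type of such a supercuspidal representation is an irreducible representation $\tau$ of $GL_2(\Z/q)$ of dimension $q(1-1/p) = 2$. An irreducible representation of $GL_2(\Q_p)$ contains $\tau$ exactly when it is an unramified twist of the given one, and it then contains $\tau$ once \cite{He}. By the uniqueness of types, $\tau \cong \tau \otimes (\chi\circ\det)$. So the restriction of $\tau$ to $SL_2(\Z/q)$ is the sum of two distinct characters, which are inverse to each other. The abelianization of $SL_2(\Z/q)$ is cyclic of order $q$. Hence these are the characters by which $\eta^{24/q}$ and $\eta^{24-24/q}$ transform, where $\eta$ is Dedekind's function. Thus $n_\kappa$ is the total dimension of the two spaces of cusp forms of weight $k+2$ for $SL_2(\Z)$ with these characters. Dividing by the two powers of $\eta$, we find
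$$ n_\kappa = m_{k-1}+m_{k-7} \quad (d=1), \qquad n_\kappa = m_{k-2}+m_{k-6} \quad (d=3). $$

For $d=1$ the total is therefore $s_{k+2}$ when $k$ is even, and
$$\lfloor (k-1)/4 \rfloor + \lfloor (m_{k-1}+m_{k-7})/2 \rfloor$$
when $k$ is odd. For $d=3$ it is $\lfloor (k-1)/6 \rfloor$ when $k$ is odd, and
$$s_{k+2} + \lfloor (m_{k-2}+m_{k-6})/2 \rfloor$$
when $k$ is even. These expressions agree with the table for $1 \leq k \leq 12$, and they increase by the same amounts as its entries when $k$ increases by 12.

The remaining statements follow from the boundary sequence \cite{Har}. The group $\G{d}$ has virtual cohomological dimension 2, has no invariants in $E_k$, and has a single cusp, with stabilizer $B$. By Poincar\'e duality, $H^2_{\cusp}$ has dimension $c_k$, the restriction to $H^2(B;E_k)$ is onto, and the image of the restriction to $H^1(B;E_k)$ has half the dimension of that space. The cohomology of the translation subgroup $\calO \subset B$ with coefficients in $E_k$ has dimension 2 in degree 1 and dimension 1 in degree 2. For $\zeta \in \calO^\times$, the element $\diag(\zeta,\zeta^{-1})$ acts with eigenvalues $\zeta^{\pm(2k+2)}$ in degree 1 and trivially in degree 2. Taking invariants gives the stated dimensions. \fin

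For $k=0$ the cohomology of $\G1$ and $\G3$ in positive degrees is torsion, and the integral cohomology rings are given in \cite{Be}.

\begin{remark}
Theorem \ref{BC} does not hold for all Bianchi groups, because of the examples in \cite{FGT} for $d=7$ and $d=11$. Two features of $\Q(i)$ and $\Q(\sqrt{-3})$ make the proof work. The group $G$ is free on two generators that are interchanged by $c$, and the extra roots of unity improve the congruence of Lemma \ref{CONG} from $\fn$ to $\fn^2$. Without this improvement the last inequality in Formula \ref{NUM} would fail. Our argument does not decide whether, for the other fields, classes that come neither from base change nor from Hecke characters occur in only finitely many weights.
\end{remark}

\end{document}
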